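\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{[\![#1]\!]}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

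\title[An intermittent Onsager theorem in the plane]{Intermittent H\"older solutions of the 2D Euler equations and the sharp threshold for energy dissipation with vorticity in Hardy spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $0<h<1/3$ and $0<\kappa<1-3h$ we construct compactly supported weak solutions of the 2D Euler equations, with prescribed energy, such that $\|u(\cdot+y,t)-u(\cdot,t)\|_{L^q}\le C|y|^{h+\kappa/q}$ for all $t$ and all $1\le q\le\infty$. Up to an arbitrarily small loss, these are the exponents of the $\beta$-model of turbulence, in the whole range where the velocity is H\"older continuous. We also show that all $C^h$ solutions with vorticity in the Hardy space $H^p$, $0<p<1$, conserve energy if and only if $h\ge(1-p)/(3-p)$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the incompressible Euler equations in the plane,
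\begin{equation}\label{euler}
\partial_tu+\dv(u\otimes u)+\nabla P=0,\qquad \dv u=0.
\end{equation}
A \emph{weak solution} is a divergence-free field $u\in C_tL^2_x$ which satisfies the first equation against smooth, compactly supported, divergence-free test fields. Smooth solutions conserve the energy $\int|u|^2dx$, while weak solutions need not. The basic problem is to determine how regular a solution can be if it dissipates energy.

\subsection{Short literature overview}

One way to measure regularity is through the vorticity. Bru\`e and Colombo \cite{BC} constructed anomalous solutions with vorticity in $L^{1,\infty}$. Buck and Modena obtained solutions with prescribed energy and vorticity in the Hardy space $H^p(\R^2)$, first for $2/3<p<1$ \cite{BM1} and then for all $p<1$ with compact support \cite{BM2}. Bru\`e, Colombo and Kumar \cite{BCK} reached $L^p$ for some $p>1$. None of these results gives a bounded velocity. Non-uniqueness with $L^p$ vorticity for large $p$, where energy is conserved, has recently been announced in \cite{Choi,Coi,HQSZ}.

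A second way is through increments $\delta_yu=u(\cdot+y)-u$. Energy is conserved if $\|\delta_yu\|^3_{L^3}=o(|y|)$ \cite{CET,CCFS}, and in particular if $u\in C^h$ with $h>1/3$. Following the programme of De Lellis and Sz\'ekelyhidi \cite{DLS}, Isett \cite{Is} proved that $1/3$ is sharp in three dimensions, and the energy was then prescribed in \cite{BDSV}. Giri and Radu \cite{GR} proved that $1/3$ is sharp in two dimensions. The two points of view lead to the following question.

\smallskip
\textbf{Q1}: \emph{For which $(h,p)$ can a solution with $u\in C^h$ and $\curl u\in H^p$ dissipate energy?}
\smallskip

This is a question about intermittency, because a bound in $H^p$ forces the small scales to occupy a small area. In the $\beta$-model of Frisch, Sulem and Nelkin \cite{FSN}, eddies of size $\ell$ have velocity $\ell^h$ and fill a fraction $\ell^{1-3h}$ of space. Thus
\begin{equation}\label{beta}
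\int|\delta_yu|^q\,dx\sim|y|^{\zeta_q},\qquad \zeta_q=hq+1-3h.
\end{equation}
These are the straight lines through $\zeta_3=1$, so they are the extreme cases among concave scaling laws with $\zeta_3=1$. De Rosa and Isett \cite{DRI} derived rigorous bounds of this form from the dimension of the dissipation.

\smallskip
\textbf{Q2}: \emph{Which of the laws \eqref{beta} can be approached by dissipative solutions of \eqref{euler}?}
\smallskip

The endpoint $h=1/3$ is Onsager's conjecture. In three dimensions, Novack and Vicol \cite{NV} reached the endpoint $h=0$, with solutions in $H^{1/2-}\cap L^{\infty-}$; see also \cite{BMNV,GKN}. To our knowledge, the range $0<h<1/3$ has remained open in every dimension, and so has the endpoint $h=0$ in the plane.

\subsection{The result}

\begin{thm}[Main Theorem]\label{main}
Let $0<h<\frac13$, $0<\kappa<1-3h$ and $0<p<\frac{\kappa}{1-h}$. For every Lipschitz function $e:[0,1]\to(0,\infty)$ there is a continuous, compactly supported weak solution $u$ of \eqref{euler} on $\R^2\times[0,1]$ such that
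\begin{enumerate}[(i)]
\item $\int_{\R^2}|u(x,t)|^2dx=e(t)$ for all $t$;
\item $\|\delta_yu(t)\|_{L^q}\le C|y|^{h+\kappa/q}$ for all $t$, all $y\in\R^2$ and all $q\in[1,\infty]$;
\item $\curl u\in C([0,1];H^p(\R^2))$.
\end{enumerate}
Moreover, for each $t_0<1$ there are infinitely many such solutions which coincide on $[0,t_0]$.
\end{thm}

This answers \textbf{Q1} completely, including the borderline case.

\begin{cor}\label{hardy}
Let $0<p<1$ and $0<h<1$. All weak solutions with $u\in L^\infty_tC^h_x$ and $\curl u\in L^\infty_tH^p_x$ conserve energy if and only if
\[
h\ge\frac{1-p}{3-p}.
\]
\end{cor}

It also answers \textbf{Q2} for $0\le h\le1/3$, in every dimension.

\begin{cor}\label{multi}
Let $d\ge2$, and let $\zeta:[0,\infty)\to[0,\infty)$ be concave with $\zeta(3)<1$. There is a H\"older continuous weak solution of the Euler equations on $\mathbb T^d\times[0,1]$, with strictly decreasing energy, such that
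\[
\sup_t\int|\delta_yu|^q\,dx\le C^q|y|^{\zeta(q)}\qquad\text{for all }1\le q<\infty,\ |y|\le1.
\]
\end{cor}

\begin{proof}
A supporting line $h_0q+\kappa_0$ of $\zeta$ at $q=3$ has $h_0,\kappa_0\ge0$ and $3h_0+\kappa_0<1$. Apply Theorem \ref{main} with slightly larger $h,\kappa$ and a strictly decreasing $e$. Replace $u$ by $\ell u(x/\ell,t)$ with $\ell$ small, extend it periodically, and let it be independent of $x_3,\dots,x_d$.
\end{proof}

\begin{rem}
\begin{enumerate}
\item Letting $h\to1/3$ recovers the two-dimensional Onsager theorem. Letting $h\to0$ gives H\"older continuous dissipative solutions in $H^{1/2-}\cap W^{1-,1}$. The proof does not rely on the results of \cite{Is,GR,NV}.
\item The solutions really are intermittent. Let $e$ be non-constant, let $\kappa=1-3h-\eta$, and let $\zeta_q$ be the supremum of the exponents $z$ with $\sup_t\|\delta_yu\|_{L^q}^q\le C|y|^z$. Then $\zeta_3\le1$ by \cite{CET}, and interpolation with (ii) gives
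\[
hq+\kappa\le\zeta_q\le hq+\kappa+\eta\max\{1,(q-1)/2\}.
\]
\item We do not reach $\kappa=1-3h$, and we make no claim about the local energy inequality.
\end{enumerate}
\end{rem}

\subsection{Technical novelties}

We use convex integration with a fixed large ratio $\lambda$ between consecutive frequencies. Each step is local in space and time.

\subsubsection{Intermittency from thin fronts}
Choose units in which the current velocity and stress vary at scale one. The stress is cancelled by shear waves of amplitude $\lambda^{-h}$ and frequency $\lambda$. These waves are not concentrated. What is concentrated is their error. They solve the equation to a very high order except in thin moving strips, the \emph{fronts}, where they are switched on and off. If the fronts fill a fraction $r$ of space, the new stress there is about $\lambda^{-h}/(r\lambda)$. The next step requires $\lambda^{-4h}$, so we may take $r\approx\lambda^{3h-1}$. This is the filling factor of the $\beta$-model. Because the fronts are tilted in space-time, the gain holds at every instant.

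\subsubsection{A local construction to all orders}
We work in small boxes moving with the fluid. Waves with different directions occupy alternating stripes of a pattern that travels much faster than the fluid. This makes transport a small perturbation and gives the pressure a local approximate inverse. The amplitudes, phases, wave profiles and induced mean flow can then be found by a single Picard iteration. The same travelling pattern is used to separate overlapping boxes and to sweep very small stresses into the fronts.

Several ingredients have precedents. Separating the directions by fast oscillation in time, and iterating the resulting correction, is the idea of \cite{GR}, following \cite{CL}. Temporal correctors for travelling patterns come from \cite{BV}. Sharp time cutoffs were used to concentrate the stress in \cite{Bu,DRH}, and boxes adapted to the flow were used in \cite{IO}. Expansions for large-amplitude waves with one phase were studied in \cite{Ch}.

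\subsection{Notation}
\begin{itemize}
\item $\xi^\perp$ is the rotation of $\xi$ by $\pi/2$, $\nabla^\perp=(-\partial_2,\partial_1)$, and $\curl u=\partial_1u_2-\partial_2u_1$.
\item A \emph{stress} is a field of symmetric traceless $2\times2$ matrices, and $u\odot v$ is the symmetric traceless part of $u\otimes v$. Matrices carry the Euclidean norm.
\item $\cB_\rho$ is the ball of radius $\rho$ about the origin of space-time $\R^2\times\R$.
\item $X\lesssim Y$ means $X\le C(\log\lambda)^CY$. Here $C$ may depend on parameters fixed before $\lambda$ and on the number of derivatives taken, but not on $\lambda$ or on the step of the iteration.
\end{itemize}

\section{Preliminaries}

We use three known facts. Let $0<p\le1$. First, $\|\cdot\|_{H^p}^p$ is subadditive. If $f$ is supported in a disc $D$ and its moments of order at most $2(1/p-1)$ vanish, then \cite[Ch.~III]{St}
\begin{equation}\label{atom}
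\|f\|_{H^p}^p\le C_p|D|\,\|f\|_{L^\infty}^p.
\end{equation}
Second, if $\hat\Phi\in C_c^\infty(\R^2\setminus\{0\})$ and $\Phi_j=4^j\Phi(2^j\cdot)$, then \cite[\S5.2]{Tr}
\begin{equation}\label{square}
\Big\|\Big(\sum_j|\Phi_j*f|^2\Big)^{1/2}\Big\|_{L^p}\le C\|f\|_{H^p}.
\end{equation}
Third, let $u\in L^\infty_tL^3_x$ be a weak solution and $u_\ell$ its spatial mollification at scale $\ell$. Then \cite{CET}
\begin{equation}\label{cet}
\big|\|u_\ell(t_2)\|_{L^2}^2-\|u_\ell(t_1)\|_{L^2}^2\big|\le\frac C\ell\int_{t_1}^{t_2}\sup_{|y|\le\ell}\|\delta_yu(t)\|_{L^3}^3\,dt.
\end{equation}

To eliminate the pressure, set $\cC=\curl\dv$ and $\cD\psi=\nabla\nabla^\perp\psi+(\nabla\nabla^\perp\psi)^T$. Then $\cD\psi$ is a stress and $\cC\cD=\Delta^2$. For divergence-free $u,v$ define
\begin{align*}
\cE(u)&=\partial_t\curl u+\cC(u\odot u)=(\partial_t+u\cdot\nabla)\curl u,\\
\cI_u(v)&=\cE(u+v)-\cE(u)=\partial_t\curl v+\cC(2u\odot v+v\odot v).
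\end{align*}
These expressions are unchanged in a \emph{moving frame}, where $x$ is replaced by $x-X(t)$ and $u$ by $u-\dot X(t)$.

\begin{dfn}[Weighted derivatives]
Fix an integer $L$. For $A,B\ge1$ and a tensor field $F$, define the function
\[
|F|_{u;A,B}=\max|Z_1\cdots Z_kF|,
\]
where $0\le k\le L$ and each $Z_l$ is one of $A^{-1}\partial_1$, $A^{-1}\partial_2$, $B^{-1}(\partial_t+u\cdot\nabla)$. We write $|F|_A=|F|_{0;A,A}$.
\end{dfn}

The quantity $|F|_{u;A,B}$ is the same in all moving frames, and is non-increasing in $A$ and $B$. Leibniz' rule gives a product estimate, and also
\begin{equation}\label{change}
|F|_{u+v;A,B}\le C_L\Big(1+\frac AB|v|_{u;A,B}\Big)^L|F|_{u;A,B}.
\end{equation}
Applying this to pass from $0$ to $u$, and then from $u$ to $0$, we obtain
\begin{equation}\label{equiv}
|u|_A\lesssim1\quad\Longrightarrow\quad |F|_A\lesssim|F|_{u;A,A}\lesssim|F|_A.
\end{equation}

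The next lemma will let us prescribe the energy after the iteration is finished.

\begin{lemma}[Decomposition of the energy]\label{energy}
Let $0<\gamma<\gamma_2<1$. Let $F\in C^{\gamma_2}(\R)$ be nonnegative, nonzero and supported in $[-1,1]$. Let $e:\R\to\R$ be bounded and Lipschitz with $\inf e>0$. There are an integer $k_*$, a decreasing geometric sequence $\tau_j$ and coefficients $0<c_{jk}\le C\tau_j^\gamma$ such that
\[
e(t)=\sum_{j\ge0}\sum_{k\in\Z}c_{jk}F(t/\tau_j-k/k_*).
\]
\end{lemma}

\begin{proof}
We may assume $\int F=1$. Fix $\gamma_1\in(\gamma,\gamma_2)$, let $[f]$ be the $C^{\gamma_1}$ seminorm, and set
\[
\|f\|_\tau=\|f\|_\infty+\tau^{\gamma_1}[f],\qquad A_\tau f(t)=\frac1{k_*}\sum_kf(k\tau/k_*)F(t/\tau-k/k_*).
\]
With $C_0$ independent of $\tau$ and $k_*$,
\begin{equation}\label{quasi}
\|f-A_\tau f\|_\tau\le C_0\tau^{\gamma_1}[f]+C_0k_*^{\gamma_1-\gamma_2}\|f\|_\infty.
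\end{equation}
Indeed, scale to $\tau=1$ and split $f=(f-f(t_*))+f(t_*)$ on $[t_*-1,t_*+1]$. The first part contributes at most $C[f]$. For the second, $A_11-1$ has mean zero and period $1/k_*$, and is bounded in $C^{\gamma_2}$ uniformly in $k_*$.

Choose $b$ and then $k_*$ so large that $b^{-\gamma}<\frac12$ and $C_0b^{-\gamma_1}+2C_0k_*^{\gamma_1-\gamma_2}\le\frac12b^{-\gamma}$. Define
\[
\tau_j=\tau_0b^{-j},\quad d_{j+1}=\tfrac12b^{-j\gamma}\inf e,\quad f_0=e,\quad f_{j+1}=f_j-A_{\tau_j}(f_j-d_{j+1}).
\]
Then $f_{j+1}-d_{j+1}=(1-A_{\tau_j})(f_j-d_{j+1})$. By \eqref{quasi}, the bound $\|f_j-d_j\|_{\tau_{j-1}}\le d_j/2$ holds for $j=1$ if $\tau_0$ is small and $k_*$ is large, and it passes from $j$ to $j+1$. Hence $f_j\to0$ and $0<f_j-d_{j+1}\le C\tau_j^\gamma$. Summing $f_j-f_{j+1}$ gives the claim.
\end{proof}

\section{Main Proposition}

Fix $h\in(0,\frac13)$ and $\eps=1/N$, with $N$ an integer, such that
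\[
\kappa':=1-3h-10\eps>0.
\]
The remaining parameters are chosen in the following order.
\begin{center}
\begin{tabular}{l|l}
Parameter & Meaning\\\hline
$K$ & an absolute constant, defined below\\
$\eps_0=6^{-K-1}\eps$ & exponent of the smallest auxiliary frequency\\
$L\ge(N+1)/\eps_0$ & number of derivatives propagated\\
$J$ & length of all expansions, large in terms of $h,\eps$\\
$\lambda$ & frequency ratio, large in terms of all the above\\
$\sigma=\lambda^{-2h-4\eps}$ & size of the stress\\
$a=\lambda^{-h-\eps}$ & amplitude of the waves\\
$r_0=\lambda^{3h-1+5\eps}$ & relative width of the fronts
\end{tabular}
\end{center}

\begin{dfn}
A \emph{pair} $(u,R)$ consists of a divergence-free field and a stress, both in $C_c^\infty(\R^2\times\R)$, with $\cE(u)=\cC R$. It is \emph{normalized} if $|\nabla u|_{u;1,1}\le1$ and $|R|_{u;1,1}\le\sigma$ everywhere.
\end{dfn}

Let $(u,R)$ be normalized. For $i=(x_i,t_i)\in\frac14\Z^3$, let $X_i$ be the trajectory of $u$ with $X_i(t_i)=x_i$. \emph{Frame $i$} has coordinates $(x-X_i(t),t-t_i)$. Let $Q_i(\rho)$ be the set which equals $\cB_\rho$ in this frame, and call $Q_i=Q_i(8)$ a \emph{box}.

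Since $|\nabla u|\le1$, Gronwall's inequality has three consequences. The sets $Q_i(1)$ cover space-time. Each box meets at most $K$ boxes, including itself, where $K$ is an absolute constant. Finally, on overlaps the changes of frame are uniformly bi-Lipschitz. We measure the size of the region carrying the stress by
\[
\rho_i=\sup_{Q_i}|R|_{u;1,1},\qquad V(u,R)=\sup_{t\in\frac14\Z}\ \sum_{i:\,t_i=t}\rho_i^{\,\eps}.
\]

\begin{prop}[Main Proposition]\label{step}
There are $\lambda\ge2$ and $C_*$, depending only on $h$ and $\eps$, such that the following holds. For every normalized pair $(u,R)$ there is a pair $(u_+,R_+)$ with these properties.
\begin{enumerate}[(i)]
\item The rescaled pair $(\hat u,\hat R)(x,t)=(\lambda^hu_+,\lambda^{2h}R_+)(\lambda^{-1}x,\lambda^{h-1}t)$ is normalized.
\item $V(\hat u,\hat R)\le\lambda^{2-\kappa'}V(u,R)$.
\item $\|(u_+-u)(t)\|_{W^{1,q}}\le C_*V(u,R)^{1/q}$ for all $t$ and $1\le q\le\infty$.
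\item $\curl(u_+-u)\in C_tH^p$ and $\|\curl(u_+-u)(t)\|^p_{H^p}\le C_pC_*V(u,R)$ for $\eps\le p\le1$.
\item Every point of $\supp(u_+-u)\cup\supp R_+$ lies within distance $C_*$ in time, and $C_*(1+\|u\|_\infty)$ in space, of a point of $\supp R$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{step}]
Choose $\gamma<1$ with $\gamma(1-h)>2h+\kappa$. Then choose $\eps\le p$ with $\kappa'>\kappa$ and $1-30\eps>\gamma$.

\emph{Step 1: a nonzero solution with compact support in space and time.}
Let $\Xi\in C_c^\infty(\R^2)$ be radial and nonzero. Let $\psi\in C_c^\infty(\R)$ equal $1$ on $[-T,T]$, where $T>C_*\sum_{n\ge0}\lambda^{-n(1-h)}$. Radial vortices are steady, so
\[
u_0=c\,\psi(t)\nabla^\perp\Delta^N\Xi,\qquad R_0=c\,\psi'(t)\cD\Delta^{N-1}\Xi
\]
is a pair. It is normalized for small $c>0$, and $\curl u_0\in C_tH^p$ by \eqref{atom}.

Apply the proposition repeatedly and undo the rescalings. We obtain pairs $(u_n,R_n)$, and the $n$-th normalized pair has $V\le C\lambda^{n(2-\kappa')}$. Therefore $v_n=u_{n+1}-u_n$ satisfies, for $k=0,1$,
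\begin{equation}\label{vn}
\|\nabla^kv_n(t)\|_{L^q}\le C\lambda^{n(k-h-\kappa'/q)},\qquad \|\curl v_n(t)\|_{H^p}^p\le C\lambda^{n(p(1-h)-\kappa')}.
\end{equation}
A normalized pair has $\|R(t)\|_{L^1}\le CV$, so also
\begin{equation}\label{Rn}
\|R_n(t)\|_{L^1}\le C\lambda^{-n(2h+\kappa')},\qquad\|\nabla u_n\|_{L^\infty}\le\lambda^{n(1-h)}.
\end{equation}
Hence $u_n$ converges uniformly to a weak solution $W$. By (v), $W$ has compact support and $W(0)=u_0(0)\ne0$. Since $p(1-h)<\kappa'$, we have $\curl W\in C_tH^p$. Summing
\[
\|\delta_yv_n\|_{L^q}\le C\lambda^{-n(h+\kappa'/q)}\min\{1,\lambda^n|y|\}
\]
shows that $W$ satisfies (ii) of the theorem with $\kappa'$, and therefore with $\kappa$.

Let $F(t)=\|W(t)\|_{L^2}^2$ and $F_n(t)=\|u_n(t)\|_{L^2}^2$. We have $F_n'=-2\int R_n:\nabla u_n$, so \eqref{Rn} gives $|F_n'|\le C\lambda^{10\eps n}$. By \eqref{vn} with $q=1$, $|F-F_n|\le C\lambda^{-n(1-2h-10\eps)}$. Choosing $n$ with $\lambda^{-n(1-2h)}\sim|t-t'|$ shows that $F\in C^{1-30\eps}$.

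\emph{Step 2: the energy.}
For $\ell,\tau>0$ the field $W_{\ell,\tau}=\frac\ell\tau W(x/\ell,t/\tau)$ is a weak solution. We may thus assume that $W$ is supported in $\{|x|<1,\ |t|<1\}$. The energy of $W_{\ell,\tau}$ is $\ell^4\tau^{-2}F(t/\tau)$. If $\ell\le1$ and $\ell^{1-h}\le\tau$, then
\begin{equation}\label{copy}
\|\delta_yW_{\ell,\tau}\|_{L^q}\le C\ell^{(2-\kappa)/q}|y|^{h+\kappa/q},\qquad\|\curl W_{\ell,\tau}\|^p_{H^p}\le C\tau^{-p}\ell^2\le C\ell^{2-\kappa}.
\end{equation}

Extend $e$ to $\R$ by constants and apply Lemma \ref{energy}, with $\tau_0\le1$. Put
\[
\ell_j=\tau_j^{1/(1-h)},\qquad n_j=\big\lceil\ell_j^{-2-2h}\sup_kc_{jk}\big\rceil.
\]
The term $(j,k)$ of the lemma is the total energy of $n_j$ disjointly supported translates of $W_{\ell,\tau_j}$, for a suitable $\ell\le\ell_j$. The choice of $\gamma$ gives
\begin{equation}\label{sum}
\sum_jn_j\ell_j^{2-\kappa}\le C\sum_j\big(\ell_j^{2-\kappa}+\ell_j^{\gamma(1-h)-2h-\kappa}\big)<\infty.
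\end{equation}
The terms $(j,k)$ and $(j,k+2k_*)$ have disjoint time supports. So $2k_*n_j$ discs of radius $\ell_j$ accommodate all copies with index $j$. By \eqref{sum} the total area of these discs is finite, and they can be placed disjointly in a bounded set.

The sum $u$ of all the copies converges uniformly, and is a weak solution with energy $e$. At each point at most two copies contribute to $\delta_yu$. Hence (ii) and (iii) follow from \eqref{copy} and \eqref{sum}. Finally, some copy is supported in $t_0<t<1$. Moving it to other free positions gives infinitely many solutions which agree on $[0,t_0]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hardy}]
The inequality $h<\frac{1-p}{3-p}$ is equivalent to $p(1-h)<1-3h$. In this case Theorem \ref{main} applies, with $\kappa$ between these two numbers.

Suppose now that $p+(3-p)h\ge1$. By the Biot--Savart law, the Littlewood--Paley pieces of $u$ are $u_j=2^{-j}\Phi_j*\curl u$, with $\Phi$ as in \eqref{square}. Since $\|u_j\|_{L^\infty}\le C2^{-jh}$, for $j\ge0$ we have
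\[
2^j\|u_j\|_{L^3}^3\le C2^{j(1-p-(3-p)h)}\|\Phi_j*\curl u\|_{L^p}^p\le C\|\Phi_j*\curl u\|_{L^p}^p.
\]
By \eqref{square} and dominated convergence, the right side is uniformly bounded and tends to $0$ for almost every $t$. The low frequencies of $u$ are bounded in $W^{1,3}$. Hence $|y|^{-1}\|\delta_yu(t)\|_{L^3}^3$ is bounded, and tends to $0$ as $y\to0$. Now let $\ell\to0$ in \eqref{cet}.
\end{proof}

\section{The Building Blocks}\label{blocks}

In this section we work in a single frame. We are given $m\in[\lambda^{\eps_0},\lambda^{\eps/6}]$, a smooth divergence-free field $u$ on $\cB_8$ with $|u|_m\lesssim1$, and a smooth stress $R$ supported in $\cB_6$. No equation relating $u$ and $R$ is assumed. Set
\[
M=m^2,\qquad\mu=M^2,\qquad\nu=M^3\le\lambda^\eps.
\]
Let $\bar F$ be the space-time mollification of $F$ at scale $1/M$, using a kernel supported in $\cB_1$ whose moments of orders $1,\dots,L$ vanish. Taylor's formula gives, on $\cB_7$,
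\begin{equation}\label{moll}
|F-\bar F|_M\le C(m/M)^L\sup|F|_m\le C\lambda^{-N-1}\sup|F|_m.
\end{equation}

\subsection{Profiles}

A \emph{profile} is a smooth function of $(x,t,s,\theta)\in\cB_7\times(\R/\Z)\times(\R/2\pi\Z)$. We write $\av\cdot_s$ and $\av\cdot_\theta$ for its averages, and $\partial_t^\circ,\nabla^\circ$ for its partial derivatives with $s,\theta$ fixed. Profiles will be evaluated at
\[
s=\nu t+\mu x_1,
\]
so we also set $\tilde\partial_t=\partial_t^\circ+\nu\partial_s$ and $\tilde\nabla=\nabla^\circ+\mu e_1\partial_s$. On profiles independent of $\theta$, the operators $\partial_t,\nabla,\cC$, and so on, are understood to be built from $\tilde\partial_t,\tilde\nabla$.

Let $r\in\{1,r_0\}$ and $\beta(s)=(r^2+\sin^23\pi s)^{1/2}$. We write $F\in\cO(A)$ if
\[
|(M^{-1}\partial^\circ_{x,t})^\alpha(\beta\partial_s)^k\partial_\theta^lF|\lesssim A\qquad\text{for all }\alpha,k,l.
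\]
For example, $\bar F\in\cO(\sup|F|)$, and $\beta$, $\beta'$ and $r/\beta$ belong to $\cO(1)$. We have $\cO(A)\cO(A')\subset\cO(AA')$ and
\begin{equation}\label{rules}
\tilde\nabla\cO(A)\subset\beta^{-1}\cO(\mu A),\qquad\tilde\partial_t\cO(A)\subset\beta^{-1}\cO(\nu A),\qquad\cO(A)\subset\beta^{-1}\cO(A)\subset\cO(A/r).
\end{equation}
Averaging preserves $\cO(A)$. Since $\int_0^1\beta^{-1}ds\lesssim1$, integration in $s$ maps $\beta^{-1}\cO(A)$ into $\cO(A)$. A profile in $\cO(A)$ which is independent of $\theta$ satisfies $|F|_{\nu/r}\lesssim A$ after evaluation.

A linear operator has \emph{size} $A'$ if it maps $\cO(A)$ into $\cO(A'A)$. The classes $\cO(A)$ control all derivatives, so composing a fixed number of such operators causes no loss of derivatives. The support of a profile always refers to the variables $(x,t)$.

\begin{lemma}[Local temporal corrector]\label{corr}
There is a linear operator $\cP$ of size $1/M$, acting on stress profiles independent of $\theta$, such that for $T\in\cO(A)$
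\[
\cP T=\nabla^\perp\Delta^N\Xi,\qquad\av{\cP T}_s=0,\qquad\partial_t\curl\cP T=\cC(T-\av T_s+E).
\]
Here $E\in\cO(M^{-J}A)$, and $\Xi$ and $E$ are supported in $\supp T$.
\end{lemma}

\begin{proof}
On profiles of mean zero in $s$, let $I$ be the inverse of $\partial_s$. Then
\[
\tilde\partial_t=\nu\partial_s(1+\nu^{-1}I\partial^\circ_t),\qquad\tilde\nabla=\mu\partial_s(e_1+\mu^{-1}I\nabla^\circ),
\]
and all these operators commute. Therefore $\partial_t\Delta^{N+1}=\nu\mu^{2N+2}\partial_s^{2N+3}(1-\mathcal K)$, where $\mathcal K$ has size $1/M$. Define
\[
Y=\nu^{-1}\mu^{-2N-2}I^{2N+3}\sum_{k=0}^{J-1}\mathcal K^k(T-\av T_s),\qquad\Xi=\cC Y.
\]
The identity holds with $E=-\mathcal K^J(T-\av T_s)$. The operator $\nabla^\perp\Delta^N\cC$ consists of $2N+3$ spatial derivatives. Their factors $\partial_s$ cancel $I^{2N+3}$, so $\cP$ has size $\mu/\nu=1/M$.
\end{proof}

\subsection{Moving a stress}

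\begin{lemma}\label{move}
Let $g(x,t,s)\in\cO(1/r)$ be a scalar with $\av g_s=1$. Suppose that $|R|_m\lesssim\rho$, where $\rho\le r^2$. There are $z=\nabla^\perp\Delta^N\Xi$ and stresses $B,E$ such that
\[
\cI_u(z)=\cC(gB-R+E)
\]
and
\[
|z|_{\nu/r}+\lambda^{-1}|\nabla z|_{\nu/r}\lesssim\rho/r,\qquad|B|_M\lesssim\rho,\qquad|E|_{\nu/r}\lesssim\lambda^{-N}\rho.
\]
The fields $\Xi,B,E$ are smooth and supported within distance $1/M$ of $\supp R$.
\end{lemma}

\begin{proof}
For a profile $z\in\cO(\rho/r)$ put
\[
B(z)=\bar R+\av{z\odot z}_s\in\cO(\rho),\qquad T(z)=gB(z)-2\bar u\odot z-z\odot z\in\cO(\rho/r).
\]
Since $\rho\le r^2$, if two such profiles satisfy $z-z'\in\cO(A)$ then $T(z)-T(z')\in\cO(A)$. Hence the iterates $z_0=0$, $z_{k+1}=\cP T(z_k)$ stay in $\cO(\rho/r)$, and $z_{J+1}-z_J\in\cO(M^{-J}\rho/r)$.

Take $z=z_{J+1}$ and $B=B(z)$. From $\av z_s=0$ we get $\av{T(z)}_s=\bar R$. Lemma \ref{corr} now gives the identity, with
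\[
E=R-\bar R+2(u-\bar u)\odot z+\cO(M^{-J}\rho/r).
\]
For large $J$, the bounds follow from \eqref{moll}, \eqref{rules} and $\mu/r\le\lambda$.
\end{proof}

\subsection{Waves with thin fronts}

Now let $r=r_0$. Our parameters satisfy
\begin{equation}\label{small}
r,\ a,\ \sigma/a^2\le1/M,\qquad\nu/r\le\lambda^{1-h},\qquad\frac{\nu a}{r\lambda}\le\lambda^{-4h-5\eps}.
\end{equation}
Let $\chi(s)=\chi_0(\beta(s)/r)$, where $\chi_0$ is a smooth nondecreasing function equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Then $\chi\in\cO(1)$, and $\chi$ vanishes near $\frac13\Z$. It equals $1$ outside the \emph{fronts}
\[
\mathcal F=\{\operatorname{dist}(s,\tfrac13\Z)\le r\}.
\]

\begin{lemma}\label{wave}
Suppose that $|R|_m\lesssim\sigma$, and write $\nn F=|F|_{u;\lambda,\lambda^{1-h}}$. There are $v=\nabla^\perp\Delta^N\Xi$ and a stress $S$ such that
\[
\cI_u(v)=\cC(S-R)
\]
and
\[
\nn v+\lambda^{-1}\nn{\nabla v}\lesssim a,\qquad\nn S\lesssim\lambda^{-4h-5\eps}\mathbf 1_{\mathcal F}+\lambda^{-N}.
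\]
The fields $\Xi$ and $S$ are smooth and supported within distance $3/M$ of $\supp R$.
\end{lemma}

\begin{proof}
We write $F\approx G$ if $F-G\in\cO(\lambda^CM^{-J/2})$, with an exponent $C$ independent of $J$. For large $J$ such a difference belongs to $\cO(\lambda^{-N})$.

\emph{Step 1: cutoffs and directions.}
Choose cutoffs $\eta(x,t),\tilde\eta(x,t)\in\cO(1)$ with values in $[0,1]$, supported within $3/M$ of $\supp R$, such that $\eta=1$ on $\supp\bar R$ and $\tilde\eta=1$ on $\supp\eta$. Define the positive weight
\[
\fa=a\,\lambda^{-N(1-\eta)}\in\cO(a).
\]
Since $\partial^\circ\log\fa\in\cO(M)$, the rules \eqref{rules} and Lemma \ref{corr} also hold for the classes $\fa\,\cO(A)$ and $\fa^2\cO(A)$. Moreover,
\begin{equation}\label{weight}
\fa^{-2}\bar R=a^{-2}\bar R\in\cO(1/M),\qquad(1-\tilde\eta^2)\fa^2\in\cO(\lambda^{-2N}).
\end{equation}

For $j=0,1,2$, the $j$-th \emph{slot} is the interval $j/3\le s\le(j+1)/3$. Let $k_j=(\cos\frac{j\pi}3,\sin\frac{j\pi}3)$. For a small symmetric traceless matrix $B$ put $b_j(B)=\sqrt{8(1+k_j\cdot Bk_j)}$. We have $\sum_jk_j\odot k_j=0$, $\sum_j(k_j\cdot Bk_j)k_j\odot k_j=\frac34B$ and $k_j^\perp\odot k_j^\perp=-k_j\odot k_j$. Therefore
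\begin{equation}\label{geom}
\frac16\sum_jb_j(B)^2\,k_j^\perp\odot k_j^\perp=-B.
\end{equation}

\emph{Step 2: the ansatz.}
The unknown is $X=(Z,B,f,H)\in\cO(M^{-1/2})$. Here $Z(x,t,s)$ is a vector and $B(x,t)$ is a stress. The scalars $f(x,t,s)$ and $H(x,t,s,\theta)$ are smooth on each closed slot, with no matching between slots, and $\av H_\theta=0$. Define the mean flow by $z=\fa^2Z$ and $U=\bar u+z$. On slot $j$, define the phase and the wave vorticity by
\begin{gather*}
\phi=k_j\cdot x+\frac1\nu\int_{j/3}^s(f-\bar u\cdot k_j)\,ds',\qquad\xi=\tilde\nabla\phi=k_j+\cO(1/M),\\
\Omega=\lambda\fa\big(\tilde\eta\,b_j(B)\cos\theta+M^{-1/2}H\big).
\end{gather*}
We will evaluate at $\theta=\lambda\phi$. Accordingly, on general profiles we set
\[
\partial_t=\tilde\partial_t+\lambda(\tilde\partial_t\phi)\partial_\theta,\qquad\nabla=\tilde\nabla+\lambda\xi\partial_\theta.
\]
These are commuting derivations, so the identities of vector calculus hold for profiles. They have size $\lambda$ and commute with $\av\cdot_\theta$. By \eqref{rules} and \eqref{small}, $\tilde\nabla$ has size $\mu/r\le\lambda/M$.

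On profiles of mean zero in $\theta$, let $\cG_0=\lambda^{-2}|\xi|^{-2}\partial_\theta^{-2}$. Then $\mathcal W=\Delta-\cG_0^{-1}$ has size $\lambda^2/M$. The operator
\[
\cG=\sum_{k=0}^{J-1}(-\cG_0\mathcal W)^k\cG_0
\]
has size $\lambda^{-2}$ and is local in $(x,t,s)$. Both $1-\cG\Delta$ and $1-\Delta\cG$ have size $M^{-J}$. The wave is
\[
w=\nabla^\perp\Delta^N\Xi_w,\qquad\Xi_w=\chi\,\cG^{N+1}\Omega.
\]
It vanishes near the ends of the slots, so it is smooth after evaluation. Replacing $\nabla$ by $\lambda k_j\partial_\theta$ and $\cG$ by $\lambda^{-2}\partial_\theta^{-2}$ makes relative errors of size $1/M$. Hence
\[
w=\fa\big(\chi\tilde\eta\,b_j(B)\sin\theta\;k_j^\perp+\cO(M^{-1/2})\big).
\]
The integral of $\chi^2$ over a slot is $\frac13+O(r)$. So \eqref{geom} gives
\begin{equation}\label{Gamma}
\Gamma:=\av{\av{w\odot w}_\theta+z\odot z}_s+\tilde\eta^2\fa^2B\in\fa^2\cO(M^{-1/2}).
\end{equation}

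Write $F^*=F-\av F_\theta$. For $\Psi_1\in\fa\,\cO(1/\lambda)$ and $\Omega_1\in\fa\,\cO(\lambda)$, both of mean zero in $\theta$, define
\[
\cN(\Psi_1,\Omega_1)=\partial_t^\circ\Omega_1+U\cdot\tilde\nabla\Omega_1+\nabla^\perp\Psi_1\cdot\tilde\nabla\curl U+(\nabla^\perp\Psi_1\cdot\nabla\Omega_1)^*.
\]
This profile has mean zero in $\theta$, and we claim that
\begin{equation}\label{Nsize}
\cN(\Psi_1,\Omega_1)\in\beta^{-1}\fa\,\cO(\mu\lambda).
\end{equation}
For the first two terms this follows from \eqref{rules}. For the third, use $\tilde\nabla\curl U\in\beta^{-1}\cO(\mu^2/r)$ and $\mu/r\le\lambda$. For the last, the cancellation $\xi^\perp\cdot\xi=0$ gives
\[
\nabla^\perp\Psi_1\cdot\nabla\Omega_1=\nabla^\perp\Psi_1\cdot\tilde\nabla\Omega_1+\lambda(\partial_\theta\Omega_1)\,\xi\cdot\tilde\nabla^\perp\Psi_1\in\beta^{-1}\fa^2\cO(\mu\lambda).
\]
Only one factor $\beta^{-1}$ occurs in \eqref{Nsize}, and integration in $s$ removes it. This is why the fronts can be so thin.

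\emph{Step 3: the Picard iteration.}
Put $T=\av{w\odot w}_\theta+2\bar u\odot z+z\odot z\in\fa^2\cO(1)$. Define the map $X\mapsto X^\sharp$ by
\begin{align*}
Z^\sharp&=-\fa^{-2}\cP T,&
f^\sharp&=-\partial^\circ_t\phi-z\cdot k_j-U\cdot(\xi-k_j),\\
B^\sharp&=\fa^{-2}(\bar R+\Gamma),&
H^\sharp&=-\frac{M^{1/2}}{\nu\lambda\fa}\int_{j/3}^s\cN(\cG\Omega,\Omega)\,ds'.
\end{align*}
By Lemma \ref{corr}, \eqref{weight}, \eqref{Gamma} and \eqref{Nsize}, we have $X^\sharp\in\cO(M^{-1/2})$.

More is true. After the cancellations in Step 2, which are identities in $X$, each component of $X^\sharp$ is $M^{-1/2}$ times a finite expression in $X$ and fixed members of $\cO(1)$. This expression uses only sums, products, linear operators of size $1$ independent of $X$, and the smooth functions $b_j$ and $\xi\mapsto|\xi|^{-2}$. Consequently
\[
X-Y\in\cO(A)\quad\Longrightarrow\quad X^\sharp-Y^\sharp\in\cO(M^{-1/2}A).
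\]

Start from $X_0=0$, put $X_{k+1}=X_k^\sharp$, and fix $X=X_{J+1}$. Then $X\approx X_J$ and $X\approx X^\sharp$. By induction, $Z,B,H$ are supported in $\supp\tilde\eta$. Since $z=-\cP T(X_J)$ exactly, $z$ has the form $\nabla^\perp\Delta^N\Xi_z$, with $\av z_s=0$, and $\dv U=0$. The four equations give, for a stress $E\approx0$ supported in $\supp\tilde\eta$,
\begin{gather}
\partial_t\curl z=\cC(\av T_s-T+E),\qquad\av T_s\approx-\bar R+(1-\tilde\eta^2)\fa^2B,\label{mean}\\
\tilde\partial_t\phi+U\cdot\xi\approx0,\qquad\nu\partial_s\Omega+\cN(\cG\Omega,\Omega)\approx0.\label{osc}
\end{gather}

\emph{Step 4: the error.}
Let $v=z+w$. Then $\cI_{\bar u}(v)=\partial_t\curl z+\cC T+\mathcal R$, where
\[
\mathcal R=\cC S_0,\qquad S_0=\cD\partial_t\Delta^{N-1}\Xi_w+2U\odot w+(w\odot w)^*\in\cO(1),\qquad\av{S_0}_\theta=0.
\]
Put $\Psi_w=\Delta^N\Xi_w$ and $\Omega_w=\Delta\Psi_w$. Writing $\mathcal R$ in transport form,
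\[
\mathcal R=\nu\partial_s\Omega_w+\cN(\Psi_w,\Omega_w)+\lambda(\tilde\partial_t\phi+U\cdot\xi)\partial_\theta\Omega_w.
\]
By \eqref{Nsize} and \eqref{osc}, $\mathcal R\in\cO(\nu\lambda a/r)$. Outside $\mathcal F$ we have $\chi=1$, hence $\Psi_w\approx\cG\Omega$ and $\Omega_w\approx\Omega$. So \eqref{osc} gives $\mathcal R\approx0$ there.

We now replace $S_0$ by the stress
\[
S_1=\cD\cC\cG^2S_0+(1-\Delta^2\cG^2)S_0.
\]
Since $\cC\cD=\Delta^2$ and $\cC$ commutes with $\Delta$, we have $\cC S_1=\cC S_0=\mathcal R$ exactly. Furthermore
\[
\cC\cG^2S_0\approx\cG^2\Delta^2\cC\cG^2S_0=\cG^2\cC\Delta^2\cG^2S_0\approx\cG^2\mathcal R,
\]
so $S_1\approx\cD\cG^2\mathcal R$. The operator $\cD\cG^2$ has size $\lambda^{-2}$ and is local in $(x,t,s)$. Thus
\begin{equation}\label{S1}
S_1\in\cO\Big(\frac{\nu a}{r\lambda}\Big),\qquad S_1\approx0\ \text{ outside }\mathcal F.
\end{equation}
Like $S_0$, the profile $S_1$ is supported in $\supp\tilde\eta$ and vanishes near the ends of the slots. By \eqref{mean} and \eqref{weight}, the required identity holds with
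\begin{equation}\label{S}
S=S_1+(R-\bar R)+2(u-\bar u)\odot v+\cO(\lambda^{-N}),
\end{equation}
and each term has the stated support.

\emph{Step 5: derivatives after evaluation.}
The operator $\nabla$ has size $\lambda$. By the first relation in \eqref{osc}, $\partial_t+U\cdot\nabla$ has size $\nu/r\le\lambda^{1-h}$. Therefore $F\in\cO(A)$ implies $|F|_{U;\lambda,\lambda^{1-h}}\lesssim A$ after evaluation.

Next, $|U|_{\nu/r}\lesssim1$, and $u-U=(u-\bar u)-z$ satisfies $|u-U|_{\nu/r}\lesssim a$. By \eqref{equiv}, $|u-U|_{U;\lambda,\lambda^{1-h}}\lesssim a\le\lambda^{-h}$. So \eqref{change} gives $\nn F\lesssim A$ for $F\in\cO(A)$. Also $\nn F\lesssim|F|_M$ for every field $F$, by \eqref{equiv}. The claimed bounds now follow from $v\in\cO(a)$, \eqref{S1}, \eqref{S}, \eqref{moll} and \eqref{small}.
\end{proof}

\section{The perturbations}

Let $(u,R)$ be a normalized pair. We first check that, in frame $i$, the velocity $u_i=u-\dot X_i$ satisfies
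\begin{equation}\label{frame}
|u_i|_1\le C\quad\text{on }\cB_8.
\end{equation}
Since $u_i(0,t)=0$, we have $u_i(x,t)=\int_0^1\nabla u_i(\tau x,t)x\,d\tau$. So bounds on the space-time derivatives of $\nabla u_i$ up to order $k$ give bounds on those of $u_i$. Writing $\partial_t=(\partial_t+u_i\cdot\nabla)-u_i\cdot\nabla$, these and the normalization bound the derivatives of $\nabla u_i$ of order $k+1\le L$. Induction gives \eqref{frame}. By \eqref{equiv}, for every $A\ge1$ the quantities $|F|_A$ computed in overlapping frames are comparable.

Let $\rho_i^*\le\sigma$ be the largest $\rho_j$ among the boxes $Q_j$ that can be reached from $Q_i$ in at most $K$ steps between intersecting boxes. The number of such boxes is bounded, so for every $t$
\begin{equation}\label{rhostar}
\sum_{i:\,|t_i-t|\le9}(\rho_i^*)^\eps\le C\,V(u,R).
\end{equation}
When $\rho_i^*=0$, all fields with index $i$ below are zero. In particular all sums are finite.

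\subsection{Separating the boxes}

Colour the boxes with $K$ colours so that boxes of the same colour are disjoint. Let $m_0=\lambda^{\eps_0}$ and $m_c=m_{c-1}^6$, so that $m_K=\lambda^{\eps/6}$. Fix a cutoff $\eta_1\in C_c^\infty(\cB_3)$ equal to $1$ on $\cB_2$, and a cutoff $\eta_2\in C_c^\infty(\cB_5)$ equal to $1$ on $\cB_4$. Fix also $g_1,g_2\in C^\infty(\R/\Z)$ with mean one and disjoint supports.

Start from $u^0=u$ and $R^0=R$, and treat the colours $c=1,\dots,K$ in turn. In each box $Q_i$ of colour $c$, apply Lemma \ref{move} in frame $i$ to the velocity $u^{c-1}$ and the stress $\eta_2R^{c-1}$, with
\[
m=m_{c-1},\qquad r=1,\qquad g=\eta_1g_1(s)+(1-\eta_1)g_2(s).
\]
Here $\nu=m_c$. Call the resulting fields $z_i,B_i,E_i$, and set on $Q_i$
\[
u^c=u^{c-1}+z_i,\qquad R_i=\eta_1g_1B_i,\qquad R^c=(1-\eta_2)R^{c-1}+(1-\eta_1)g_2B_i.
\]
Outside these boxes put $u^c=u^{c-1}$ and $R^c=R^{c-1}$. Then
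\[
\cE(u^c)=\cC\Big(R^c+\sum_{\mathrm{colour}(i)\le c}(R_i+E_i)\Big).
\]
By induction, on every box $Q_j$ we have $|u^c-\dot X_j|_{m_c}\lesssim1$ and $|R^c|_{m_c}\lesssim\max_k\rho_k$, where $Q_k$ ranges over the boxes within $c$ steps of $Q_j$. So the lemma applies at each stage, and
\begin{equation}\label{cut}
|R_i|_{m_K}+|z_i|_{m_K}+\lambda^{-1}|\nabla z_i|_{m_K}\lesssim\rho_i^*,\qquad|E_i|_{m_K}\lesssim\lambda^{-N}\rho_i^*.
\end{equation}

Let $i$ have colour $c$, and measure distances in frame $i$. The stress $R^c$ vanishes on $Q_i(2)$. Because $g_1$ and $g_2$ have disjoint supports, $\supp R^c$ is at distance at least $c_0/m_c$ from $\supp R_i\subset Q_i(3)$, with $c_0>0$ absolute. All later $R^{c'}$, and all $R_j$ of later colour, are supported within distance $C/m_c^2$ of $\supp R^c$.

For large $\lambda$ we draw two conclusions. First, $R^K$ vanishes on every $Q_i(1)$, so $R^K=0$. Second, the supports of the $R_i$ are at mutual distance at least $c_1/m_K$, with $c_1>0$ absolute.

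\subsection{Treating the separated stresses}

Now apply Section \ref{blocks} in frame $i$ to the velocity $u^K$ and the stress $R_i$, with $m=m_K$ and $r=r_0$. Let $\mathcal F_i\subset Q_i(7)$ be the fronts.
\begin{itemize}
\item If $\rho_i^*>\lambda^{-3}$, let $v_i,S_i$ be given by Lemma \ref{wave}.
\item If $0<\rho_i^*\le\lambda^{-3}$, then $\rho_i^*\le r_0^2$. Apply Lemma \ref{move} with $g=(1-\chi)/\av{1-\chi}_s$, which belongs to $\cO(1/r_0)$ and vanishes outside the fronts. Put $v_i=z$ and $S_i=gB+E$.
\end{itemize}
In both cases $\cI_{u^K}(v_i)=\cC(S_i-R_i)$, and $v_i$ is supported within $3/m_K^2$ of $\supp R_i$. The $v_i$ therefore have disjoint supports. It follows that
\[
u_+=u^K+\sum_iv_i=u+\sum_i(z_i+v_i),\qquad R_+=\sum_i(S_i+E_i)
\]
is a pair. Each term with index $i$ is supported in $Q_i(7)$.

\section{Estimates of the perturbations and of the curl in Hardy space}

From now on $\nn F=|F|_{u^K;\lambda,\lambda^{1-h}}$. By \eqref{equiv}, in every frame $\nn F\lesssim|F|_A$ for $m_K\le A\le\lambda^{1-h}$.

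\begin{lemma}\label{vel}
We have $\nn{\nabla u_+}\lesssim\lambda^{1-h-\eps}$, and $|F|_{u_+;\lambda,\lambda^{1-h}}\lesssim\nn F$ for every $F$.
\end{lemma}

\begin{proof}
In the first case above $a\le\lambda^3\rho_i^*$. In the second, $\rho_i^*/r_0\le\lambda\rho_i^*\le\lambda^{-2}\le a$. So in both cases
\begin{equation}\label{vi}
\nn{v_i}+\lambda^{-1}\nn{\nabla v_i}\lesssim\min\{a,\lambda^3\rho_i^*\}.
\end{equation}
Together with \eqref{cut} and the bounded overlap of the boxes, this gives $\nn{\nabla u_+}\lesssim1+\lambda\sigma+\lambda a\lesssim\lambda^{1-h-\eps}$. The second claim follows from \eqref{change}, since $\nn{u_+-u^K}\lesssim a\le\lambda^{-h}$.
\end{proof}

\begin{lemma}\label{norms}
Statements (iii) and (iv) of Proposition \ref{step} hold.
\end{lemma}

\begin{proof}
By \eqref{cut} and \eqref{vi}, $\|(z_i+v_i)(t)\|_{W^{1,\infty}}\le\lambda^5\rho_i^*$ for large $\lambda$. This field is supported in a disc of radius $8$, and vanishes unless $|t-t_i|\le8$. Since $\rho_i^*\le1$, (iii) follows from \eqref{rhostar} and the bounded overlap.

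Moreover, $\curl(z_i+v_i)=\Delta^{N+1}\Xi_i$ for a smooth, compactly supported $\Xi_i$. Its moments of order at most $2N+1$ therefore vanish, and \eqref{atom} applies for $p\ge1/N=\eps$. Hence
\[
\|\curl(u_+-u)(t)\|_{H^p}^p\le C_p\lambda^{5}\sum_{|t_i-t|\le8}(\rho_i^*)^p\le C_pC_*V(u,R).
\]
Applying \eqref{atom} to differences in time gives continuity in $H^p$.
\end{proof}

\section{Estimates of the new error}

\begin{lemma}[Size]\label{size}
We have $\nn{R_+}\lesssim\lambda^{-4h-5\eps}$ and
\[
\nn{R_+}\lesssim\lambda^3\sum_i\rho_i^*\big(\mathbf 1_{\mathcal F_i}+\lambda^{-N}\mathbf 1_{Q_i(7)}\big).
\]
\end{lemma}

\begin{proof}
For $E_i$ use \eqref{cut}. If $\rho_i^*>\lambda^{-3}$, both bounds for $S_i$ follow from Lemma \ref{wave}. Otherwise Lemma \ref{move} gives $\nn{S_i}\lesssim\lambda\rho_i^*\mathbf 1_{\mathcal F_i}+\lambda^{-N}\rho_i^*$, and $\lambda\rho_i^*\le\lambda^{-2}\le\lambda^{-4h-5\eps}$.
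\end{proof}

Lemmas \ref{vel} and \ref{size} give
\begin{equation}\label{renorm}
|\nabla\hat u|_{\hat u;1,1}\lesssim\lambda^{-\eps},\qquad|\hat R|_{\hat u;1,1}\lesssim\lambda^{-\eps}\sigma.
\end{equation}
So $(\hat u,\hat R)$ is normalized for large $\lambda$.

\begin{lemma}[Concentration]\label{conc}
For large $\lambda$, $V(\hat u,\hat R)\le C\lambda^{2+4\eps}r_0V(u,R)$, with $C$ independent of $\lambda$.
\end{lemma}

\begin{proof}
Let $\hat Q_k$ be the boxes of $(\hat u,\hat R)$, viewed in the old coordinates, and let $\hat\rho_k$ be the corresponding amplitudes. Consider those centred at one given time $t$. Their centres form a square lattice of mesh $1/(4\lambda)$. Each has radius $8/\lambda$ and follows a trajectory of $u_+$ for a time $16\lambda^{h-1}$.

Suppose that $\hat Q_k$ meets $Q_i(7)$. In frame $i$ the velocity $u_+$ is bounded, by \eqref{frame}, \eqref{cut} and \eqref{vi}. So $\hat Q_k$ has diameter at most $C\lambda^{h-1}$ in that frame. In particular $|t_i-t|\le9$, and there are at most $C\lambda^2$ such $k$.

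On $\hat Q_k$ the phase $s=\nu t+\mu x_1$ of frame $i$ varies by at most $C\nu\lambda^{h-1}\le r_0$. Hence, if $\hat Q_k$ meets $\mathcal F_i$, its centre satisfies $\operatorname{dist}(s,\frac13\Z)\le2r_0$. At time $t$ this condition describes at most $C\mu$ strips, of bounded length and of width $4r_0/\mu\ge1/\lambda$. They contain at most $Cr_0\lambda^2$ centres.

Lemmas \ref{vel} and \ref{size} give, for large $\lambda$,
\[
\hat\rho_k\le\lambda^4\sum_i\rho_i^*\Big(\mathbf 1_{\{\hat Q_k\cap\mathcal F_i\ne\emptyset\}}+\lambda^{-N}\mathbf 1_{\{\hat Q_k\cap Q_i(7)\ne\emptyset\}}\Big),
\]
where the extra factor $\lambda$ absorbs $\lambda^{2h}$ and the logarithms. Raise this to the power $\eps$ and sum over $k$. Using $N\eps=1$ and \eqref{rhostar}, we obtain
\[
\sum_k\hat\rho_k^{\,\eps}\le C\lambda^{2+4\eps}(r_0+\lambda^{-1})V(u,R).
\]
Since $\lambda^{-1}\le r_0$, the lemma follows.
\end{proof}

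\section{Proof of the main proposition}

The constants in $\lesssim$ depend only on $h,\eps,L,J$, and not on the normalized pair. We can therefore fix a single $\lambda$ for which all the preceding statements hold. Statement (i) follows from \eqref{renorm}. We have
\[
\lambda^{2+4\eps}r_0=\lambda^{2-\kappa'-\eps},
\]
so Lemma \ref{conc} gives (ii) once $\lambda^\eps\ge C$. Statements (iii) and (iv) are Lemma \ref{norms}.

Finally, $u_+-u$ and $R_+$ are supported in boxes with $\rho_i^*>0$. Each such box is within $K$ steps of a box meeting $\supp R$. A box has duration $16$ and spatial diameter at most $16(1+\|u\|_\infty)$. This proves (v). \qed

\end{document}
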